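# Aldous's $n^{3/2}$ conjecture is false: anomalous relaxation of random rotations on binary trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aldous conjectured that the flip walk on triangulations of a convex $n$-gon has relaxation time of order $n^{3/2}$. We disprove this by a power of $n$: the relaxation time is at least $cn^{1.759}$. For the companion chain, nearest neighbour interchange on leaf-labelled binary trees, we prove that the relaxation time is $n^{\theta+o(1)}$ for an exponent $\theta$ strictly between $3/2$ and $2$.

## 1. Introduction

Let $\mathcal P_n$ be the set of triangulations of a convex $n$-gon. Let $\mathcal C_n$ be the set of *cladograms*: unrooted trees with leaves labelled $1,\dots,n$ and all other vertices of degree three. These sets encode the binary bracketings of a word and of a set, the objects of Schröder's first and third problems. In both cases a uniform tree, with distances divided by $\sqrt n$, converges to a multiple of the Brownian continuum random tree [1, 11]. Pitman and Rizzolo [14] treat all four of Schröder's problems in a unified way.

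Each set carries a basic local dynamics with uniform stationary law.

* The **flip walk** on $\mathcal P_n$ picks a uniform diagonal and replaces it by the other diagonal of its quadrilateral. On the dual binary tree this is a rotation.
* The **nearest neighbour interchange (NNI) walk** on $\mathcal C_n$ picks a uniform internal edge. It then pairs the four subtrees around that edge in one of the two other ways, chosen uniformly. This is a standard move in phylogenetic Monte Carlo.

Write $t_{\rm rel}=1/(1-\lambda_2)$, where $\lambda_2$ is the second largest eigenvalue of the transition matrix. The scaling limit suggests its order. The distance between two typical leaves has fluctuations of order $\sqrt n$, and it changes by $\pm1$ about once every $\sqrt n$ steps. It should therefore relax in about $n^{3/2}$ steps. Aldous conjectured that $t_{\rm rel}=\Theta(n^{3/2})$ for the flip walk [2, 3], and in [3] he posed the problem for triangulations and cladograms together.

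**Previous results.** For the flip walk, the best lower bound was $\Omega(n^{3/2})$, due to Molloy, Reed and Steiger [13]. The upper bound on the mixing time was lowered to $\widetilde O(n^5)$ by McShine and Tetali [12] and to $\widetilde O(n^3)$ by Eppstein and Frishberg [9]. A 2026 preprint of Alev, Frishberg, Sarantis and Tetali [5] gives $\widetilde O(n^2)$.

For the NNI walk, the distance between two leaves, used as a test function, gives $t_{\rm rel}=\Omega(n^{3/2})$. The best upper bound we know of is $O(n^4)$, due to Spade, Herbei and Kubatko [17]. Sharp results are known for a different, nonlocal chain, which reinserts a leaf anywhere in the tree [4, 10, 16]. None of these results is used below.

**Theorem 1.** There is $c>0$ such that, for all $n\ge4$, the flip walk satisfies
$$t_{\rm rel}(\mathcal P_n)\ge c\,n^{(32+3\sqrt5)/22},\qquad \frac{32+3\sqrt5}{22}=1.7594\ldots$$

**Theorem 2.** For the NNI walk, the limit
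$$\theta=\lim_{n\to\infty}\frac{\log t_{\rm rel}(\mathcal C_n)}{\log n}$$
exists and satisfies
$$\frac32<\frac{39}{23}\le\theta\le 2-\frac1{1792}<2 .$$
Moreover, $t_{\rm rel}(\mathcal C_n)\ge c\,n^{39/23}$ for some $c>0$ and all $n\ge 4$.

The lower bounds also hold for the mixing times, since $t_{\rm mix}(1/4)\ge(t_{\rm rel}-1)\log2$. We do not determine $\theta$, and for triangulations we prove only the lower bound.

**Method.** For the lower bounds, we lift a slow function from $n$ to $n+1$ leaves by ignoring the new leaf. This alone gives the exponent $3/2$. Adding a multiple of the function's gradient at the edge carrying the new leaf saves a further fraction of order $1/n$ of its energy. These savings multiply to a power of $n$ (Section 3).

For the upper bound, sliding a subtree a distance $L$ along a path has the diffusive cost $L^2$. One can instead fold part of the path into a side branch, cross it in one move, and unfold it. Folds of very different lengths use mostly different transitions, and averaging over the lengths reduces the cost to $L^{2-\varepsilon}$ (Section 4). A renormalisation inequality turns this into a spectral gap bound and shows that the exponent exists (Section 5).

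## 2. Notation

Let $\Omega_n$ be $\mathcal P_n$ or $\mathcal C_n$, with the uniform measure. We identify a triangulation with its dual tree, whose edges are the sides and diagonals. Every $T\in\Omega_n$ has $2n-3$ edges, of which $n-3$ are internal. Write $e\sim e'$ if the distinct edges $e,e'$ share a vertex of the tree. An edge is identified with its chord, or with the split of the leaves that it induces. Thus a move at $e$ preserves every other edge.

For an internal edge $e$, the *fibre* of $(T,e)$ consists of $T$ and the one or two trees obtained from it by a move at $e$. Let $Q_ef(T)$ be $f(T)$ minus the mean of $f$ on this fibre. Put $Q_ef=0$ for external $e$. Define
$$Hf=\sum_eQ_ef,\qquad D(f,g)=\langle f,Hg\rangle,\qquad D(f)=D(f,f)=\mathbb E\sum_e(Q_ef)^2 .$$
Both walks are irreducible, so $\tau_n=\sup_f \operatorname{Var}(f)/D(f)$ is finite, the supremum being over nonconstant $f$. Comparing $H$ with the transition matrices gives
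$$t_{\rm rel}(\mathcal P_n)=\tfrac12(n-3)\tau_n,\qquad t_{\rm rel}(\mathcal C_n)=\tfrac23(n-3)\tau_n. \tag{1}$$
The letters $c,C$ denote positive constants that may change from line to line. They never depend on $n$ or $f$.

## 3. The lower bounds

We treat both models at once, using the following constants.

| | $\chi$ | $\rho$ | $K=4(1+\rho)(\rho+2\chi)-1$ | $\gamma=\frac12(1+1/K)$ |
|---|---|---|---|---|
| $\mathcal P_n$ | $1/8$ | $(\sqrt5-1)/4$ | $(1+3\sqrt5)/4$ | $(10+3\sqrt5)/22$ |
| $\mathcal C_n$ | $1/6$ | $1/3$ | $23/9$ | $16/23$ |

By (1), it suffices to prove $\tau_n\ge cn^\gamma$. In this section $m=2n-3$.

### 3.1 Inserting a leaf

We use Rémy's construction [15]. A *slot* $x$ of a cladogram $T$ is an edge $e$, and $T+x$ is obtained by attaching leaf $n+1$ to the middle of $e$. This is a bijection from pairs $(T,x)$ to $\mathcal C_{n+1}$.

A slot of a triangulation is a pair $x=(i,e)$, where $e$ is a side or diagonal and the polygon vertex $i$ is an endpoint of $e$. To form $T+x$, split $i$ into two consecutive vertices and thicken $e$ into a triangle. For each fixed $i$ this is a bijection onto $\mathcal P_{n+1}$, whose inverse contracts the new side.

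Thus the set $X_n$ of pairs $(T,x)$ is a disjoint union of copies of $\Omega_{n+1}$: one copy for cladograms and $n$ for triangulations. Give $X_n$ the uniform measure, and let $H$ act on each copy. Then $D$ on $X_n$ is the average of the Dirichlet forms of the copies. Under this measure $T$ is uniform, and the edge $e$ of the slot is uniform among the $m$ edges of $T$.

There are two kinds of moves from $T+x$.

1. For each internal edge $e'\ne e$ of $T$, we may move $T$ at $e'$ and keep the slot.
2. For each internal tree vertex $v$ at an end of $e$, we may move at the half of $e$ next to $v$. This keeps $T$ and changes the slot. For cladograms, the fibre consists of the three slots at $v$. For triangulations, it consists of $(i,e)$ and $(i,e')$, where $e'$ is the other side of the triangle $v$ that contains $i$.

**Lemma 3.** Let $f:\Omega_n\to\mathbb R$ and $a_e=Q_ef$. On $X_n$ define $F(T,x)=f(T)$ and $r(T,x)=a_e(T)$, where $e$ is the edge of $x$. Then
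$$D(F)=\Big(1-\frac1m\Big)D(f),\qquad D(F,r)=\frac{\|Hf\|^2-D(f)}m,\qquad D(r)\le\frac{\|Hf\|^2+KD(f)}m .$$

The last bound is a Bochner-type estimate, in the spirit of [6].

*Proof.* The list of moves gives $HF(T,x)=Hf(T)-a_e(T)$. Taking inner products with $F$ and with $r$ gives the two identities. The list also gives
$$mD(r)=\mathbb E\sum_{e\ne e'}(Q_{e'}a_e)^2+\chi\,\mathbb E\sum_{e\sim e'}(a_e-a_{e'})^2, \tag{2}$$
with sums over ordered pairs. To check the value of $\chi$ for cladograms, note that the squared deviations of three numbers from their mean sum to $1/6$ of the sum of their ordered squared differences. For triangulations, each slot has conditional probability $1/(2m)$. Its moves of the second kind contribute $(a_e-a_{e'})^2/4$, and each ordered adjacent pair arises once.

Suppose $e,e'$ are distinct, internal and not adjacent. The trees obtained by moves at these two edges form a product of two fibres, on which $Q_e$ and $Q_{e'}$ are commuting orthogonal projections. So $(Q_{e'}a_e)^2$ and $a_ea_{e'}$ have the same sum over this product. If either edge is external, both vanish. Since $\|Hf\|^2=D(f)+\mathbb E\sum_{e\ne e'}a_ea_{e'}$, equation (2) becomes
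$$mD(r)=\|Hf\|^2-D(f)+\mathbb E\sum_{e\sim e'}\Psi(e,e'), \tag{3}$$
where
$$\Psi(e,e')=(Q_{e'}a_e)^2+\chi(a_e-a_{e'})^2-a_ea_{e'} .$$
Put $\beta=(1+\rho)(\rho+2\chi)$. We claim that
$$\mathbb E\sum_{e\sim e'}\Psi(e,e')\le\beta\,\mathbb E\sum_{e\sim e'}a_e^2=4\beta D(f). \tag{4}$$
Together with (3), this proves the lemma.

Two external edges contribute nothing to (4). If $e$ is internal and $e'$ is external, then $\Psi(e,e')+\Psi(e',e)=2\chi a_e^2\le\beta a_e^2$.

Group the remaining terms according to the tree obtained by contracting $e$ and $e'$. It has one vertex of degree five. Let $\Gamma$ be the graph whose vertices are the edges that can be inserted at this vertex, two of them being joined if they are compatible. For triangulations, $\Gamma$ is the $5$-cycle of diagonals of a pentagon. For cladograms, it is the disjointness graph on the $2$-subsets of a $5$-set, that is, the Petersen graph.

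The terms in one group correspond to the directed edges $(u,v)$ of $\Gamma$. Take $(u,v)$ uniform, and let $P$ be the simple random walk operator of $\Gamma$. On this group $f$ is a symmetric function of $(u,v)$. By orthogonal projection, write
$$f=h(u)+h(v)+f_0,\qquad \mathbb E[f_0\mid u]=\mathbb E[f_0\mid v]=0 .$$
Then
$$a_v=f-\mathbb E[f\mid u]=f_0+h(v)-Ph(u),\qquad Q_ua_v=f_0-Ph(u)+P^2h(v).$$
In $\mathbb E\Psi$ and $\mathbb Ea_v^2$ there are no cross terms between $f_0$ and $h$, or between different eigenspaces of $P$. The part $f_0$ contributes $0$ to $\mathbb E\Psi$. A unit eigenfunction $h$ with eigenvalue $\lambda$ gives
$$\mathbb Ea_v^2=1-\lambda^2,\qquad \mathbb Ea_ua_v=-\lambda(1-\lambda^2),\qquad \mathbb E(Q_ua_v)^2=\lambda^2(1-\lambda^2).$$
Hence it gives $\mathbb E\Psi=(1+\lambda)(\lambda+2\chi)\,\mathbb Ea_v^2$.

The eigenvalue $1$ contributes nothing. The other eigenvalues are $(-1\pm\sqrt5)/4$ for the $5$-cycle, and $1/3$ and $-2/3$ for the Petersen graph. In both cases the factor $(1+\lambda)(\lambda+2\chi)$ is largest at $\lambda=\rho$. This proves (4). ∎

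### 3.2 A slow observable

Let $w(T)$ be the sum of the distances between all unordered pairs of leaves. Equivalently, $w(T)=\sum_ek_el_e$, where $e$ separates $k_e$ leaves from $l_e=n-k_e$ leaves. Put
$$w_n=\mathbb E_{\Omega_n}w,\qquad \varphi_n=w/w_n-1 .$$

**Lemma 4.** On $X_n$ we have
$$\mathbb E[\varphi_{n+1}(T+x)\mid T]=\varphi_n(T),\qquad \mathbb E\big(\varphi_{n+1}(T+x)-\varphi_n(T)\big)^2\le Cn^{-3/2}.$$
In particular, $\sup_n\|\varphi_n\|<\infty$.

*Proof.* There are $2k_e-2$ edges on one side of $e$ and $2l_e-2$ on the other. Insertion at $e$ itself doubles $e$, and the new external edge always contributes $n$. Therefore
$$m\,\mathbb E[w(T+x)\mid T]=mn+\sum_e\big[(2k_e-1)(k_e+1)l_e+(2l_e-1)k_e(l_e+1)\big]=(2n+2)w(T).$$
This proves the first claim. It also gives $w_{n+1}=(1+5/m)w_n$, so $w_n\asymp n^{5/2}$.

The increment $w(T+x)-w(T)$ lies in $[0,2n^2]$ and has mean $5w_n/m$. Its second moment, and hence its expected conditional variance, is $O(n^{7/2})$. Dividing by $w_{n+1}^2$ gives the second claim. The last claim follows because $\|\varphi_{n+1}\|^2-\|\varphi_n\|^2\le Cn^{-3/2}$. ∎

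*Proof of Theorem 1 and of the lower bound in Theorem 2.* Define
$$I_n=\langle\varphi_n,H^{-1}\varphi_n\rangle=\sup_g\big(2\langle g,\varphi_n\rangle-D(g)\big).$$
Since $I_n\le\tau_n\|\varphi_n\|^2\le C\tau_n$, it suffices to show that $I_n\ge cn^\gamma$.

Take $f=H^{-1}\varphi_n$, so that $D(f)=I_n$ and $\|Hf\|\le C$. Define $F$ and $r$ as in Lemma 3. Averaging the variational formula over the copies of $\Omega_{n+1}$ gives
$$I_{n+1}\ge2\langle g,\varphi_{n+1}\rangle-D(g)\qquad\text{for all }g:X_n\to\mathbb R. \tag{5}$$

By Lemma 4, $\langle F,\varphi_{n+1}\rangle=I_n$. So the choice $g=F$ gives $I_{n+1}\ge(1+1/m)I_n$. We have $I_6>0$, because $w$ takes both values $54$ and $55$ on $\Omega_6$. Hence
$$I_n\ge c\sqrt n\qquad(n\ge6). \tag{6}$$

Now choose $g=F+r/K$. Lemma 3 gives
$$D(g)\le\Big(1-\frac{2\gamma}m\Big)I_n+\frac Cn .$$
Also $\|r\|^2=I_n/m$ and $\mathbb E[r\,\varphi_n(T)]=\|\varphi_n\|^2/m\ge0$. By Lemma 4 and Cauchy–Schwarz,
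$$\langle r,\varphi_{n+1}\rangle\ge-Cn^{-5/4}\sqrt{I_n}.$$
Substituting in (5), and then using (6), we obtain
$$I_{n+1}\ge\Big(1+\frac{2\gamma}m\Big)I_n-\frac Cn-Cn^{-5/4}\sqrt{I_n}\ \ge\Big(1+\frac\gamma n-Cn^{-3/2}\Big)I_n .$$
Multiplying these inequalities from a fixed large $n$ onwards gives $I_n\ge cn^\gamma$. ∎

## 4. Sliding faster than diffusion

From now on we work with cladograms. Fix $f:\mathcal C_n\to\mathbb R$.

### 4.1 Transfers

A *rooted tree* means a rooted, unordered, leaf-labelled binary tree, possibly a single leaf. Let $\mu(U)$ be the smallest label of $U$. Write $(U,V)$ for the rooted tree with children $U,V$. Write $\langle U,V,W\rangle$ for the cladogram obtained by joining three rooted trees to a new vertex.

A *word* $\sigma=s_1\cdots s_L$ is a sequence of rooted trees, called its letters. Its reversal is $\bar\sigma$, and
$$\sigma U=(s_1,(s_2,\dots(s_L,U)\dots)).$$
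Suppose that $\mu(s_i)>\mu(U)$ for all $i$. Then $\sigma$ and $U$ can be recovered from $\sigma U$ and $L$, by removing $L$ times the child of the root that does not contain the smallest label. We call this *popping*.

A *transfer of length $L$* is a tuple $\omega=(\sigma;U,V,W)$, where $\sigma$ has $L$ letters, the $L+3$ leaf sets partition $\{1,\dots,n\}$, and
$$\mu(s_i)>\mu(\omega):=\max\{\mu(U),\mu(V),\mu(W)\}\quad\text{for all } i.$$
It describes $L$ NNI moves from $\langle\sigma U,V,W\rangle$ to $\langle U,\bar\sigma V,W\rangle$. Each move takes one letter from the first branch to the second. Put
$$\delta(\omega)=f(\langle U,\bar\sigma V,W\rangle)-f(\langle\sigma U,V,W\rangle).$$
Let $\mathbb A$ denote averaging over all orders of the letters of $\sigma$, and set
$$\Delta=\mathbb A\delta,\qquad S_L=\sum_{\omega\text{ of length }L}\Delta(\omega)^2 .$$

Transfers of length one correspond bijectively to directed NNI moves. The letter is the one of the four subtrees with the largest $\mu$, and $U,V$ are its partners before and after the move. Thus
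$$S_1=6|\mathcal C_n|D(f). \tag{7}$$

If $\sigma=\alpha\beta\xi$, the transfer $(\beta;\xi U,\bar\alpha V,W)$ is a *segment* of $\omega$ with *offset* $|\alpha|$. When $\omega$ is cut into consecutive segments, their values of $\delta$ add up to $\delta(\omega)$. By popping, $\omega$ is determined by its length together with one segment and that segment's offset.

We will use the following counting bound. Let $\mathcal W$ be a set of transfers closed under reordering the letters. Assign to each $\omega\in\mathcal W$ a list of transfers of length $l$. Suppose that the $\mathbb A$-average of the size of the list is everywhere at most $N$, and that each transfer appears at most $M$ times in all the lists together. Then, for any choice of signs,
$$\Big\|\mathbb A\sum_{\eta\in\text{list}}\pm\Delta(\eta)\Big\|^2_{\ell^2(\mathcal W)}\le NMS_l. \tag{8}$$
Indeed, by Cauchy–Schwarz the square at each $\omega$ is at most $N\,\mathbb A\sum_\eta\Delta(\eta)^2$, and $\mathbb A$ preserves sums over $\mathcal W$.

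Cutting a transfer into single moves gives $S_L\le L^2S_1$. We now improve the exponent.

**Proposition 5.** Let $z=2-1/896$. If $L$ is a power of two, then $S_L\le2L^zS_1$.

### 4.2 Folding

Let $\omega=(\sigma;U,V,W)$ have length $r\ge1$. Write $\sigma=\alpha s\beta$, where $s$ is the letter with the smallest $\mu$. Let $h$ be the rooted tree $\alpha\bar\beta s$. Define five transfers:
$$\begin{aligned}
\omega_0&=(h;\,U,V,W),\\
\omega_1&=(\beta;\,U,\ s,\ \bar\alpha(V,W)),&\omega_2&=(\bar\alpha;\,(V,W),\ \bar\beta s,\ U),\\
\omega_3&=(\beta;\,V,\ s,\ \bar\alpha(U,W)),&\omega_4&=(\bar\alpha;\,(U,W),\ \bar\beta s,\ V).
\end{aligned}$$
Here $\omega_0$ has length one, and $\mu(\omega_i)=\mu(s)$ for $1\le i\le4$.

We have the identity $\langle\alpha(X,Y),V,W\rangle=\langle X,Y,\bar\alpha(V,W)\rangle$. It shows that $\omega_1$ followed by $\omega_2$ leads from $\langle\sigma U,V,W\rangle$ to $\langle(h,U),V,W\rangle$. Likewise, $\omega_3$ followed by $\omega_4$ leads from $\langle U,\sigma V,W\rangle$ to $\langle U,(h,V),W\rangle$. The transfer $\omega_0$ joins these two endpoints. Averaging over orders removes the distinction between $\sigma V$ and $\bar\sigma V$, so
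$$\Delta(\omega)=\mathbb A\big[\delta(\omega_1)+\delta(\omega_2)+\delta(\omega_0)-\delta(\omega_4)-\delta(\omega_3)\big]. \tag{9}$$

A segment $\eta$ of $\omega_i$, for $1\le i\le 4$, is said to have *type* $i$. For types $1$ and $3$, its *depth* is $|\alpha|$. For types $2$ and $4$, its depth is the number of letters of $\bar\alpha$ that come after it. The depth is always less than $r$.

The key point is that **the depth is determined by $\eta$ and its type, without knowing $r$.** Of the three rooted trees in $\eta$, take the third for types $1,3$ and the first for types $2,4$. The depth is the distance from the root of that tree to the most recent common ancestor of its leaves with labels below $\mu(\eta)=\mu(s)$. Indeed, $U$, $V$ and $W$ all contain such labels, and the letters of $\alpha$ contain none.

### 4.3 Proof of Proposition 5

Let $R=2^{14}$ and $\Lambda=R^{64}=2^{896}$, so that $\Lambda^{2-z}=2$. For $L\le\Lambda$ the claim follows from $S_L\le L^2S_1$. Otherwise write $L=\Lambda b$ and put $Z^2=2b^zS_1$. By induction, $S_l\le Z^2(l/b)^z$ for all powers of two $l\le b$.

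Fix a *scale* $r\in\{Rb,R^2b,\dots,R^{64}b\}$. Cut each transfer $\omega$ of length $L$ into $L/r$ segments of length $r$, called *blocks*, and apply (9) to each block. Then cut each of the transfers $\omega_1,\dots,\omega_4$ of each block into segments called *pieces*. Take first as many pieces of length $b$ as possible. Cut the remainder according to the binary expansion of its length, in decreasing order.

Reordering the letters within a piece changes neither its three rooted trees nor the position of $s$ in its block. So under $\mathbb A$ we may replace $\delta$ by $\Delta$ for every piece. This writes $\Delta(\omega)$ as the $\mathbb A$-average of a signed sum of terms $\Delta(\eta)$, where $\eta$ runs over the pieces and the transfers $\omega_0$.

**Multiplicities.** At a fixed scale, a given transfer $\eta$ of length $l$ occurs at most $2L/l$ times as a piece of a given type. To see this, choose the index of the block, in $L/r$ ways. Choose the offset of $\eta$ in $\omega_i$, in at most $r/l$ ways, since it is a multiple of $l$. The depth and the offset determine $|\alpha|$, and hence $|\beta|$. Popping then recovers the block, up to the order of the two trees in $(V,W)$ or $(U,W)$. Finally, the block and its index determine $\omega$.

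Similarly, a given transfer occurs at most $L$ times as an $\omega_0$: choose the block index and $|\alpha|$, and pop $h$.

We split the signed sum into three parts and estimate their $\ell^2$ norms by (8).

**(a) Pieces shorter than $b$, and the transfers $\omega_0$.** For each $l<b$ there are at most $4L/r$ pieces of length $l$, and the multiplicity is at most $8L/l$. There are $L/r$ transfers $\omega_0$. So this part has norm at most
$$\sum_{l<b}\sqrt{\frac{32L^2S_l}{rl}}+\sqrt{\frac{L^2S_1}r}\le\Lambda Z\sqrt{\frac br}\Big(\sqrt{32}\sum_{j\ge1}2^{-j(z-1)/2}+1\Big)\le\frac{16\Lambda Z}{\sqrt R}.$$
Here the sum over $l$ runs over powers of two, and the geometric series is less than $2.5$.

**(b) Pieces of length $b$ and depth less than $r/R$.** Under $\mathbb A$, the number $|\alpha|$ in each block is uniform on $\{0,\dots,r-1\}$. So each of the types $1,3$ gives on average at most $r/(Rb)$ such pieces per block. For each of the types $2,4$, the depths are spaced $b$ apart, so there are at most $r/(Rb)$ such pieces per block. We may therefore take $N=4\Lambda/R$ and $M=8\Lambda$ in (8). The norm is at most $6\Lambda Z/\sqrt R$.

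**(c) Pieces of length $b$ and depth in $[r/R,r)$.** Sum this part over all $64$ scales. The intervals $[r/R,r)$ are disjoint, so a piece and its type determine the scale. The combined lists therefore still have multiplicity at most $8\Lambda$. Each combined list has at most $64\cdot2\Lambda$ entries. The sum over scales thus has norm at most $32\Lambda Z$.

Averaging the $64$ representations of $\Delta$ gives
$$\sqrt{S_L}\le\Lambda Z\Big(\frac{32}{64}+\frac{22}{128}\Big)<\frac{\Lambda Z}{\sqrt2}$$
when $Z>0$; the case $Z=0$ is trivial. Hence $S_L\le\Lambda^zZ^2=2L^zS_1$. ∎

## 5. The upper bound and the existence of the exponent

### 5.1 Skeletons and the quartet constant

Let $4\le k\le n$, and call the leaves $1,\dots,k$ *marks*. The *skeleton* of $T\in\mathcal C_n$ is the cladogram $t\in\mathcal C_k$ that they induce. Each of its $q=2k-3$ edges $e$ corresponds to a path in $T$, from which a word of rooted trees hangs. Let $A_e$ be the set of leaves of this word.

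A given set of $j$ leaves carries $(2j-1)!!$ words, with $(-1)!!=1$, because these words correspond to cladograms with $j+2$ leaves. So for uniform $T$:

* the skeleton $t$ is uniform;
* given $t$, the ordered partition $A=(A_e)$ has law $\nu_q(A)\propto\prod_e(2|A_e|-1)!!$, with empty parts allowed;
* given $(t,A)$, the words are independent and uniform.

The law $\nu_q$ is that of a Pólya urn that starts with one ball of each of $q$ colours and adds two balls of the drawn colour at each step.

Put $g(t,A)=\mathbb E[f\mid t,A]$. If $t,t'$ differ by one move, identify their edges by matching the removed edge with the new one, and define
$$J(t,t')=\mathbb E_{\nu_q}\big(g(t,A)-g(t',A)\big)^2 .$$
When $k=4$ we write $(u,B)$ in place of $(t,A)$. Let $\kappa_n$ be the least constant such that
$$J(u,u')\le\kappa_nD(f)\qquad\text{for all }f:\mathcal C_n\to\mathbb R\text{ and all }u\ne u'\text{ in }\mathcal C_4 .$$

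**Lemma 6.** For every $p\in(z/2,1]$ we have $\kappa_n\le C_pn^p$.

*Proof.* By symmetry take $u=12|34$ and $u'=13|24$. A tree with skeleton $u$ has a unique representation
$$T=\langle\sigma(X_3,X_4),X_1,X_2\rangle$$
in which $X_i$ contains leaf $i$. Put $T'=\langle\sigma(X_2,X_4),X_1,X_3\rangle$. The map $T\mapsto T'$ is a bijection onto the trees with skeleton $u'$, and it preserves $B$. With $Y=\mathbb A[f(T')-f(T)]$, we therefore have
$$g(u',B)-g(u,B)=\mathbb E[Y\mid u,B]. \tag{10}$$

The transfers $(\sigma;(X_3,X_4),X_1,X_2)$ and $(\sigma;(X_2,X_4),X_1,X_3)$ start at $T$ and $T'$. Their endpoints differ by one move. Cut both transfers according to the binary expansion of $L=|\sigma|$, in decreasing order.

Fix a power of two $N\ge2$, and consider the trees with $N/2\le L+1<N$. A segment of the first transfer reveals how many letters remain after it: this is the depth of the common ancestor of leaves $3,4$ in its first tree. So the segment and its offset determine $T$. The same holds for the second transfer, using leaves $2,4$. A segment of length $l$ has at most $N/l$ possible offsets. The connecting move and $L$ also determine $T$.

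By (8) and Proposition 5, the $\ell^2$ norm of $Y$ on these trees is at most
$$2\sum_{l<N}\sqrt{(N/l)S_l}+\sqrt{NS_1}\le C\sqrt{N^zS_1},$$
where $l$ runs over powers of two. Summing over $N$, and using $2p>z$ and (7), gives
$$\mathbb E\big[Y^2(L+1)^{-2p}\mid u\big]\le C_pD(f). \tag{11}$$

Given $(u,B)$, the number $d=L+1$ is the distance between two specified leaves of a uniform cladogram with some number $j\le n$ of leaves. Inserting a leaf increases $d$ by one with probability $d/(2j-3)$. Induction from $j=2$ gives $\mathbb E\,d(d+1)=2(2j-3)$. Hence $\mathbb E[(L+1)^{2p}\mid u,B]\le(4n)^p$. Applying Cauchy–Schwarz in (10), followed by (11), proves the lemma. ∎

### 5.2 Regions

Let $e$ be an internal edge of the skeleton $t$. Its *region* consists of the five paths of $T$ corresponding to $e$ and its four neighbours, together with the trees hanging from them. At the far end of each of the four outer paths lies a rooted subtree of $T$, possibly a single mark. Collapsing these four subtrees to leaves gives a cladogram, whose number of leaves $j$ we call the *size* of the region.

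Replacing this cladogram by an arbitrary one on the same $j$ leaves gives the *class* of $(T,e)$. Equivalently, a class is specified by the fibre of $(t,e)$ and the words outside the region. The classes partition the pairs $(T,e)$. Each class is a copy of $\mathcal C_j$, and its moves are moves of $\mathcal C_n$.

Let $\bar f(T,e)$ be the mean of $f$ on the class of $(T,e)$, and put
$$V_k(f)=\mathbb E\sum_{e\text{ internal in }t}\big(f(T)-\bar f(T,e)\big)^2 .$$

For a set $E$ of edges of $t$, let $\operatorname{Var}_Ef$ be the conditional variance given $t$ and the words outside $E$. If $E$ lies in the region of $e$, then $\bar f(T,e)$ is constant under this conditioning. Every edge, and every adjacent pair of edges, lies in some region. A region contains five edges and six unordered adjacent pairs. Therefore
$$\mathbb E\sum_e\operatorname{Var}_{\{e\}}f\le5V_k(f),\qquad \mathbb E\sum_{\{e,e'\}:\,e\sim e'}\operatorname{Var}_{\{e,e'\}}f\le6V_k(f). \tag{12}$$

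For $p\in[1/2,1]$ define
$$\hat\tau_p(n)=\max_{4\le j\le n}\frac{\tau_j}{j^p},\qquad \hat\kappa_p(n)=\max_{4\le j\le n}\frac{\kappa_j}{j^p}.$$
Let $\pi$ be a uniform permutation of the labels $5,\dots,n$. Replacing $f$ by $f\circ\pi$ does not change $\operatorname{Var}f$, $D(f)$ or the quartet quantities $J(u,u')$.

**Lemma 7.** There is an absolute constant $C_0$ such that, for $6\le k\le n$ and $p\in[1/2,1]$,
$$\mathbb E_\pi V_k(f\circ\pi)\le C_0\,\hat\tau_p(n)\Big(\frac{n\log k}k\Big)^pD(f).$$

*Proof.* Averaging over $\pi$ amounts to keeping $f$ and choosing the last $k-4$ marks uniformly, independently of $T$. Let $j_*$ be the largest size of a region. Apply the definition of $\tau_j$ in each class. Each edge of $T$ lies in at most five regions, so the left side is at most
$$5\hat\tau_p(n)\,\mathbb E\Big[j_*^p\sum_{e\in T}(Q_ef)^2\Big].$$

Fix $T$ and embed it in the plane. This orders the leaves $5,\dots,n$ cyclically. Let $\ell$ be the length of the longest run of unmarked leaves in this order. Each $A_e$ is a union of at most two unmarked intervals, one on each side of its path. So $j_*\le4+10\ell$.

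A union bound over the random marks gives $\mathbb P(\ell\ge x\mid T)\le ke^{-x(k-5)/n}$. Thus $\mathbb E[j_*\mid T]\le Cn(\log k)/k$, and Jensen's inequality finishes the proof. ∎

### 5.3 A spectral gap for the urn

For functions of $A=(A_1,\dots,A_q)$ under $\nu_q$, let
$$Q_{ij}=I-\mathbb E[\,\cdot\mid A_l,\ l\ne i,j].$$
The next proof follows the treatment of the Kac walk by Carlen, Carvalho and Loss [8] and Caputo [7].

**Lemma 8.** For $q\ge3$ and any number of leaves,
$$\operatorname{Var}G\le\frac4{q+2}\sum_{i<j}\|Q_{ij}G\|^2 .$$

*Proof.* First let $q=3$. The operator $\mathcal K\psi(A)=\mathbb E[\psi(A_2)\mid A_1=A]$ is self-adjoint for the law of $A_1$. The functions $\psi_S(A)=\mathbf 1\{S\subseteq A\}$ form a basis. For $|S|=j$, the urn description gives
$$\mathcal K\psi_S(A)=\frac{(2j-1)!!}{(2j)!!}\mathbf 1\{S\cap A=\varnothing\}=\frac{(2j-1)!!}{(2j)!!}\sum_{S'\subseteq S}(-1)^{|S'|}\psi_{S'}(A).$$
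So $\mathcal K$ is triangular. Its eigenvalues $\lambda$ on mean-zero functions are $(-1)^j(2j-1)!!/(2j)!!$ with $j\ge1$, and they lie in $[-1/2,3/8]$.

On mean-zero functions, $\sum_{i=1}^3\mathbb E[\,\cdot\mid A_i]=\Phi\Phi^*$, where $\Phi(\psi_1,\psi_2,\psi_3)=\sum_i\psi_i(A_i)$. The block matrix $\Phi^*\Phi$ has $I$ on the diagonal and $\mathcal K$ elsewhere. Its eigenvalues $1+2\lambda$ and $1-\lambda$ are at most $7/4$. Hence $Q_{12}+Q_{13}+Q_{23}\ge5/4$ on mean-zero functions.

For general $q$, let $M=\sum_{i<j}Q_{ij}$. For a set $S$ of three indices, let $M_S$ be the sum of its three projections. Conditioning on the other parts gives $M_S^2\ge\frac54M_S$. Projections belonging to disjoint pairs commute, so their products are nonnegative. Each pair lies in $q-2$ triples. Consequently
$$M^2\ge\sum_SM_S^2-(q-3)M\ge\Big(\tfrac54(q-2)-(q-3)\Big)M=\frac{q+2}4M .$$
The kernel of $M$ consists of the constants, and the lemma follows. ∎

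### 5.4 Two comparison inequalities

**Lemma 9.** For $6\le k\le n$, with $\kappa_n^*=\max_{4\le j\le n}\kappa_j$,
$$\operatorname{Var}f\le53\,V_k(f)+C_k\kappa_n^*D(f).$$

*Proof.* Given $(t,A)$, the words are independent. The Efron–Stein inequality and (12) give
$$\mathbb E\operatorname{Var}(f\mid t,A)\le5V_k(f).$$
It remains to bound $\operatorname{Var}g$.

Suppose that $t,t'$ differ by a move at $e$. Condition on the skeleton lying in their common fibre, and on the words outside the region of $e$. This selects a class. Inside it, $t$ and $t'$ are two of the three quartets on the four collapsed leaves. Apply the definition of $\kappa_j$ in this class, and average over the outside words by Jensen's inequality. Since the fibre has probability $3/|\mathcal C_k|$, we get
$$J(t,t')\le|\mathcal C_k|\,\kappa_n^*D(f). \tag{13}$$

A *numbered skeleton* $s$ is a skeleton whose edges are numbered $1,\dots,q$, with the external edge of mark $i$ numbered $i$. Let $G_s(A_1,\dots,A_q)$ be the corresponding value of $g$. Moves act on numbered skeletons, the new edge inheriting the number of the removed one.

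These moves connect all numbered skeletons. Indeed, they connect $\mathcal C_k$. Given two adjacent internal edges, fix a planar embedding and flip these edges alternately five times. This goes once round the five triangulations of a pentagon, and returns the same skeleton with the two numbers exchanged. The internal edges form a connected subtree, so these exchanges generate all their permutations.

Let $\bar G$ be the mean of $G_s$ over all $s$. By (13) and the triangle inequality,
$$\|G_s-\bar G\|^2\le C_k\kappa_n^*D(f)\qquad\text{for every } s. \tag{14}$$

In a uniform numbered skeleton, any two given edges $i,j$ are adjacent with probability at least $1/q$. For two external edges the probability is $1/(2k-5)$. In the other cases it is at least $1/(k-3)$, since every edge has an internal neighbour. Lemma 8 and (14) now give
$$\operatorname{Var}\bar G\le4\,\mathbb E_s\sum_{i<j,\ i\sim j}\|Q_{ij}\bar G\|^2\le8\,\mathbb E_s\sum_{i<j,\ i\sim j}\|Q_{ij}G_s\|^2+C_k\kappa_n^*D(f).$$

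The function $Q_{ij}G_s$ is the conditional expectation, given $(t,A)$, of
$$f-\mathbb E[f\mid t,\text{ words outside }\{i,j\}].$$
By Jensen's inequality and (12), the first term on the right above is at most $48V_k(f)$. Finally, $\operatorname{Var}g=\operatorname{Var}\bar G+\mathbb E_s\|G_s-\bar G\|^2$, and (14) completes the proof. ∎

**Lemma 10.** For $6\le k\le n$ and $u\ne u'$ in $\mathcal C_4$, we have $J(u,u')\le6\tau_kV_k(f)$.

*Proof.* We first name the edges of $t\in\mathcal C_k$ canonically. Root $t$ at the branch point $o$ of the leaves $1,2,3$. Label each other internal vertex by the larger of the smallest labels in its two child subtrees. The vertex labelled $i$ is the point where leaf $i$ attaches to the tree spanned by $1,\dots,i-1$. So each of $4,\dots,k$ is used exactly once.

Give the name $i^*$ to the edge leading from this vertex towards $o$, and the name $i$ to the external edge of leaf $i$. When indexed by these names, $A$ is independent of $t$. We write $g(t,A)$ with this indexing.

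*A move at $e$ preserves the name of every edge outside its region.* If $e$ is not incident to $o$, its two endpoints carry the two larger of the minima of the three subtrees below them, both before and after the move. If $e$ is incident to $o$, one endpoint is always the root, and the other carries the minimum of the subtree containing none of $1,2,3$. No other vertex changes its label.

Now fix a fibre in $\mathcal C_k$. The class mean $\bar f(T,e)$ depends only on the words outside the region. Their law given $(t,A)$ is the same for the three skeletons $t$ in the fibre. Hence $\mathbb E[\bar f(T,e)\mid t,A]$ is constant along the fibre. The variance of $g(\cdot,A)$ on the fibre is at most its mean squared distance from this constant. By Jensen's inequality, and summing over fibres,
$$\mathbb E\,D\big(g(\cdot,A)\big)\le V_k(f),$$
where $D$ on the left is the Dirichlet form of $\mathcal C_k$. Thus
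$$\mathbb E\operatorname{Var}(g\mid A)\le\tau_kV_k(f). \tag{15}$$

The marks $1,2,3,4$ induce the five-part partition $B$ of $\{5,\dots,n\}$ in $T$. They also induce a five-part partition $B^\circ$ of $\{5,\dots,k\}$ in $t$. Both are indexed by $x\in\{1,2,3,4,4^*\}$. For $i\ge5$, the vertex labelled $i$ lies on, or hangs from, the same quartet path as leaf $i$. Therefore
$$B_x=A_x\cup\bigcup_{i\in B^\circ_x}\big(\{i\}\cup A_i\cup A_{i^*}\big).$$
So $B$ is a function of $(B^\circ,A)$. Moreover, the quartet is uniform and independent of $(B^\circ,A)$.

Put $h_u=\mathbb E[g\mid u,B^\circ,A]$. By Jensen's inequality, $J(u,u')\le\mathbb E(h_u-h_{u'})^2$. The squared difference of two out of three numbers is at most six times the variance of the three. Hence $J(u,u')\le6\,\mathbb E\operatorname{Var}(g\mid A)$, and (15) finishes the proof. ∎

### 5.5 Proof of Theorem 2

Fix $k_0\ge6$ such that $53\,C_0(\log k_0/k_0)^{1/2}\le1/2$. Apply Lemma 9 with $k=k_0$ to $f\circ\pi$, average over $\pi$, and use Lemma 7. For $n\ge k_0$ and $p\in[1/2,1]$ this gives
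$$\frac{\tau_n}{n^p}\le\frac12\hat\tau_p(n)+C_{k_0}\hat\kappa_p(n).$$
Taking maxima, and absorbing the finitely many values $n<k_0$, we obtain an absolute constant $C_1$ such that
$$\hat\tau_p(n)\le C_1\big(1+\hat\kappa_p(n)\big). \tag{16}$$
By Lemma 6, $\tau_n=O(n^p)$ for every $p>z/2=1-1/1792$. Together with Section 3, this shows that
$$\zeta:=\liminf_{n\to\infty}\frac{\log\tau_n}{\log n}\in\Big[\frac{16}{23},\,1-\frac1{1792}\Big].$$

Now let $p\in(\zeta,1]$. By the definition of $\zeta$, there is $k\ge6$ with
$$6C_0\tau_k\Big(\frac{\log k}k\Big)^p\le\frac1{2C_1}.$$
Apply Lemma 10 to $f\circ\pi$, average, and use Lemma 7. This gives $\kappa_n/n^p\le\hat\tau_p(n)/(2C_1)$ for all $n\ge k$. Substituting in (16),
$$\hat\tau_p(n)\le C_1\big(1+\hat\kappa_p(k)\big)+\tfrac12\hat\tau_p(n).$$
So $\hat\tau_p(n)$ is bounded in $n$, that is, $\tau_n=O(n^p)$.

Letting $p\downarrow\zeta$ shows that $\log\tau_n/\log n\to\zeta$. By (1), the limit in Theorem 2 exists and equals $\theta=1+\zeta\in[39/23,\ 2-1/1792]$. ∎
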